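\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Non-uniqueness of the inviscid limit under fast rotation]
{On the non-uniqueness of the inviscid limit of the rapidly rotating $3D$ Navier--Stokes equations with smooth data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the unforced $3D$ Navier--Stokes equations with Coriolis force in a periodic box, when the viscosity $\nu$ tends to zero and the rate of rotation satisfies $|\Omega|\ge e^{1/\nu}$. For a dense set of aspect ratios we construct one smooth initial datum, in any prescribed Gevrey class of order $s>1$, for which this limit is not unique. In a time bounded independently of $\nu$, the energy climbs a chain of resonant triads to a frequency that tends to infinity. (i) Along one sequence of viscosities it then comes back, and the flow is again close to the initial wave. (ii) Along another sequence the large scales stay almost empty. A continuum of intermediate limits occurs as well. Moreover, (i) and (ii) are interchanged by a perturbation of the datum of amplitude $\nu^2$, located at a frequency that tends to infinity. This is a finite predictability horizon in the sense of Lorenz. The proof embeds an infinite Toda chain of equal masses in the limit resonant system.
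\end{abstract}

\maketitle

MSC Subject Classifications: 35Q30, 35Q86, 76U05, 76F02.\\

Keywords: fast rotation; limit resonant system; vanishing viscosity; non-uniqueness; predictability

\section{Introduction}
A homogeneous incompressible fluid in a frame rotating about the vertical axis $e_3$ is described by
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u-\nu\Delta u+\Omega\,e_3\times u+\nabla\phi=0,\qquad \nabla\cdot u=0,\qquad u|_{t=0}=u_0 .
\end{equation}
Here $u$ is the velocity, $\phi$ the pressure, $\nu>0$ the viscosity and $\Omega\in\mathbb R$ the rate of rotation. We work in a periodic box. There is no external force, and the Coriolis force does no work. Geophysical flows have small $\nu$ and large $|\Omega|$, and we ask whether a smooth datum determines the large scales of the flow in this regime.

When $|\Omega|\to\infty$ only resonant interactions survive, and the flow is governed by a limit resonant system \cite{S94,BMN97,CDGG06}. Babin, Mahalov and Nicolaenko showed that for almost every aspect ratio the inviscid limit system consists of the $2D$ Euler equations and linear equations driven by them \cite{BMN97}. It is therefore globally regular. For the inviscid primitive equations, Ghoul, Ibrahim, Lin and Titi \cite{GILT} found a limit system with the same triangular structure. They proved that it approximates well-prepared analytic solutions on time intervals that grow without bound. In both cases the limit is determined by the datum for all time.

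The remaining boxes have true three-wave resonances. For fixed $\nu>0$ the limit system of \eqref{NS} is still globally regular \cite{BMN99}; see \cite{KY18} for weaker dissipation on the cubic torus. Without viscosity much less is known. Golse, Mahalov and Nicolaenko \cite{GMN08} found large bursts of enstrophy in finite clusters of triads. These works leave open what happens when $\nu\to0$ as well.

This is an instance of a general question: does vanishing viscosity select a unique flow? Lorenz \cite{L69} argued that errors at arbitrarily small scales reach the largest scale within a fixed time. This ``real butterfly effect'' is discussed for the Navier--Stokes equations in \cite{PDS14}, and related behavior has been studied in shell models \cite{M16,MM26}. Singularities of the $3D$ Euler equations from smooth data have recently been reported (see \cite{ABC26,Z26}), which makes the question a concrete one. Selection is known to fail for scalars advected by prescribed rough fields \cite{CCS23,HT23}, and for fluids driven by rough forces \cite{BCCDS,C23,ACM25}. It also fails among weak solutions outside the Leray--Hopf class \cite{BV19}. Non-unique unforced Leray--Hopf solutions are constructed in \cite{HQSZ26}, starting from a singular datum. We know of no earlier example for an incompressible fluid with a fixed smooth datum and no force.

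We give such an example for \eqref{NS}, in the joint limit $\nu\to0$, $|\Omega|\ge e^{1/\nu}$. The datum is a small Gevrey perturbation of a cellular flow. At a fixed later time, the fraction of the energy carried by the wavenumbers $|\xi|\le1$ has every number of $[\eps,1-\eps]$ as a limit point, where $\eps>0$ is as small as we please. This holds for all Leray--Hopf solutions. Both the fast rotation and the choice of the box are essential to the proof, and we make no claim for fixed $\Omega$.

Several ideas come from earlier work. The helical form of the nonlinearity is taken from \cite{W92}. Building a set of frequencies that is closed under resonances and carries a simple model is the method of \cite{CKSTT}. Very small seeds that time an abrupt transfer of energy are used in \cite{T16}; see also \cite{CDP26}. Alternating behavior along a sequence of viscosities appears in \cite{CCS23,HT23}. The hard-sphere limit of the Toda chain \cite{T89} is classical, and an infinite row of balls colliding in finite time appears in \cite{PL96}. The new ingredients are the exact chain inside the resonant system, and the observation that viscosity, long before it dissipates anything, creates walls that reflect or trap the cascade.

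The paper is organized as follows. Section 2 fixes the notation and recalls the interaction of helical waves. In section 3 we choose the box and reduce the limit resonant system to a chain of particles. Section 4 follows the energy up this chain and back. In section 5 we state and prove the main result, Theorem \ref{main}, and its consequences. The appendix classifies the resonances.

\section{Preliminaries}
\subsection{Functional settings}
The box has periods $2\pi/\beta_1,2\pi/\beta_2,2\pi/\beta_3$, so the wave vectors form the lattice $\Gamma=\beta_1\mathbb Z\times\beta_2\mathbb Z\times\beta_3\mathbb Z$. All vector fields are real, divergence free and of zero mean. For $u=\sum_{\xi\in\Gamma}\hat u(\xi)e^{i\xi\cdot x}$ we set
\[
\|u\|^2=\sum_\xi|\hat u(\xi)|^2,\qquad |u|_j=\sum_\xi(1+|\xi|)^j|\hat u(\xi)| .
\]
We say that $u$ is in the Gevrey class $G^s$ if $|\hat u(\xi)|\le Ce^{-\tau|\xi|^{1/s}}$ for some $C,\tau>0$. The projection onto $|\xi|\le K$ is $\Pi_K$, and the Leray projection is $\mathbb P$. We write $B(u,v)=\mathbb P(u\cdot\nabla v)$ and $\cL u=\mathbb P(e_3\times u)$. The group $e^{t\cL}$ acts unitarily on each Fourier coefficient.

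We use the classical weak--strong stability estimate (see, e.g., \cite{CDGG06}). The Coriolis term is skew-symmetric and does not enter it.

\begin{lemma}\label{stab}
Let $u$ be a Leray--Hopf solution of \eqref{NS}, and let $u^a$ be a smooth solution of the same equations with a force $F$. Then
\[
\|u(t)-u^a(t)\|\le\Big(\|u_0-u^a(0)\|+\int_0^t\|F\|\Big)\exp\int_0^t\|\nabla u^a\|_{L^\infty}.
\]
\end{lemma}

\subsection{Helical waves and reformulation of the problem}
A \emph{wave} is a function $he^{i\xi\cdot x}$ with $|h|=1$, $i\xi\times h=\lambda h$ and $\lambda=\pm|\xi|$. On it $\cL$ acts as $-i\omega$, where $\omega=\xi_3/\lambda$ is its frequency. The conjugate wave has the same $\lambda$ and the opposite frequency.

Since $-B(u,u)=\mathbb P(u\times\operatorname{curl}u)$, two waves with wave vectors $\eta,\zeta$ and amplitudes $a_\eta,a_\zeta$ drive a wave at $\xi=\eta+\zeta$ at the rate
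\begin{equation}\label{coef}
(\lambda_\zeta-\lambda_\eta)\,J\,a_\eta a_\zeta,\qquad J=\bar h_\xi\cdot(h_\eta\times h_\zeta),\qquad
|J|=\frac{|\eta\times\zeta|\,|\lambda_\xi+\lambda_\eta+\lambda_\zeta|}{2\sqrt2\,|\xi||\eta||\zeta|}.
\end{equation}
To compute $|J|$, take $h_\xi=(\mathbf n+i\,\xi\times\mathbf n/\lambda_\xi)/\sqrt2$, and likewise for $\eta$ and $\zeta$, where $\mathbf n$ is a unit normal to the three wave vectors.

The \emph{detuning} of the interaction is $\Phi=\omega_\eta+\omega_\zeta-\omega_\xi$. Let $B_r$ be the part of $B$ made of the interactions with $\Phi=0$. The limit resonant system is
\begin{equation}\label{res}
\partial_tU+B_r(U,U)=\nu\Delta U .
\end{equation}

Suppose that $\xi=\eta+\zeta$, $\omega_\eta=\vartheta_1\omega_\xi$ and $\omega_\zeta=\vartheta_2\omega_\xi$, with $\vartheta_1+\vartheta_2=1$ and $\omega_\xi\ne0$. The identity $\xi_3=\eta_3+\zeta_3$ reads $\lambda_\xi=\vartheta_1\lambda_\eta+\vartheta_2\lambda_\zeta$. Apply \eqref{coef} to the three pairs formed from these waves and their conjugates. The triad contributes
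\begin{equation}\label{triad}
\dot a_\xi=-\bar\gamma\,a_\eta a_\zeta,\qquad \dot a_\eta=\vartheta_1\gamma\,a_\xi\bar a_\zeta,\qquad \dot a_\zeta=\vartheta_2\gamma\,a_\xi\bar a_\eta,\qquad \gamma=(\lambda_\eta-\lambda_\zeta)\bar J .
\end{equation}

Let $\mathcal R$ be the group of matrices $R=\operatorname{diag}(r_1,r_2,r_3)$ with $r_j=\pm1$, acting on fields by $u\mapsto Ru(R\,\cdot)$. We write $[\xi]$ for the orbit of a vector $\xi$. The operator $B$ is equivariant, and $R$ multiplies every frequency by $r_1r_2$. Hence $B_r$ is equivariant too, although $\cL$ is not.

\section{Limit resonant system}
\subsection{Choice of the box}
Let $m\ge50$ be a large integer, $M=2m+1$, and $\mu\in[0.8,0.9]$. Define $k_1,k_3>0$ by $k_1^2=(1+\mu)/2$ and $k_3^2=(1-\mu)/2$, and put
\begin{gather*}
k=(k_1,0,k_3),\qquad p=(-mk_1,\,y,\,(m+1)k_3),\qquad q=((m+1)k_1,\,-y,\,-mk_3),\\
b=|p|,\qquad c=|q|,\qquad \vartheta_1=\frac{m+1}{b},\qquad \vartheta_2=\frac mc .
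\end{gather*}
The sum $\vartheta_1+\vartheta_2$ exceeds $1$ at $y=0$ and decreases to $0$ as $y\to\infty$. We fix $y=y(\mu)>0$ by $\vartheta_1+\vartheta_2=1$; it is continuous in $\mu$. Since $c^2-b^2=M\mu$, we have $b<M<c$ and, uniformly in $\mu$,
\begin{equation}\label{asy}
c-b=\frac\mu2+O(M^{-1}),\qquad y=\frac{\sqrt3}2M+O(1),\qquad \vartheta_1-\vartheta_2=\frac{1+\mu/4}{M}+O(M^{-2}).
\end{equation}
The positive frequencies at $k,p,q$ are $k_3,\vartheta_1k_3,\vartheta_2k_3$. Set $\tilde q=\operatorname{diag}(-1,1,-1)q$ and $\tilde k=(-k_1,0,k_3)$. We obtain two resonant triads,
\begin{equation}\label{two}
k=p+q,\qquad M\tilde k=p+\tilde q,
\end{equation}
whose values of $(\lambda_\xi,\lambda_\eta,\lambda_\zeta)$ are $(1,b,-c)$ and $(M,b,c)$. The second triad reproduces the orbit of $k$ at an $M$ times smaller scale. By \eqref{coef}, the moduli of their coefficients $\gamma$ are
\[
\alpha_1=\frac{(b+c)(1+b-c)\sqrt{y^2+M^2k_1^2k_3^2}}{2\sqrt2\,bc},\qquad
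\alpha_2=\frac{(c-b)(M+b+c)\sqrt{y^2+k_1^2k_3^2}}{2\sqrt2\,bc}.
\]

\begin{lemma}\label{equal}
For every large $m$ there is $\mu\in(0.8,0.9)$ such that $\alpha_1=\alpha_2=:\alpha>0$.
\end{lemma}
\begin{proof}
By \eqref{asy}, $\alpha_1/\alpha_2\to\frac{2(2-\mu)}{3\mu}\sqrt{(4-\mu^2)/3}$ as $m\to\infty$. This limit exceeds $1.05$ at $\mu=0.8$ and is below $0.85$ at $\mu=0.9$. The intermediate value theorem applies.
\end{proof}

We fix such a $\mu$. We call the box \emph{admissible} if $k_1/\beta_1$, $y/\beta_2$ and $k_3/\beta_3$ are integers. For each $m$, the aspect ratios of admissible boxes are dense. In an admissible box $\Gamma$ contains
\[
\Sigma=\bigcup_{n\ge0}M^n\big([k]\cup[p]\cup[q]\big).
\]
The following lemma is proved in the appendix.

\begin{lemma}\label{closure}
If $m$ is large, there is $c_0>0$ with the following property. Consider an interaction of two waves with $\eta,\zeta\in\Sigma$ whose coefficient \eqref{coef} is nonzero. Either $|\Phi|\ge c_0$, or it is one of the resonant interactions \eqref{triad} in an image of a triad \eqref{two} under some $M^nR$, $n\ge0$, $R\in\mathcal R$, or the conjugate of one.
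\end{lemma}

From now on $m$ is fixed, and constants may depend on it.

\subsection{Reduction to a chain}
For $n\ge0$ put
\[
\kappa_n=\alpha\sqrt{\vartheta_1\vartheta_2}\,M^n,\qquad \sigma_n=\tfrac12\nu(c^2+b^2)M^{2n},\qquad \delta_n=\tfrac12\nu(c^2-b^2)M^{2n}>0 .
\]
Consider the following system for real unknowns. Terms with index $-1$ are absent, and primes are labels, not derivatives:
\begin{equation}\label{chain}
\begin{aligned}
\dot A_n&=-\tfrac{\kappa_n}2\big(f_n^2-g_n^2+f_n'^2-g_n'^2\big)\\
&\quad+\tfrac{\kappa_{n-1}}2\big(f_{n-1}^2-g_{n-1}^2-f_{n-1}'^2+g_{n-1}'^2\big)-\nu M^{2n}A_n,\\
\dot f_n&=\kappa_n(A_n-A_{n+1})f_n-\sigma_nf_n+\delta_ng_n,\\
\dot g_n&=-\kappa_n(A_n-A_{n+1})g_n-\sigma_ng_n+\delta_nf_n,\\
\dot f'_n&=\kappa_n(A_n+A_{n+1})f'_n-\sigma_nf'_n+\delta_ng'_n,\\
\dot g'_n&=-\kappa_n(A_n+A_{n+1})g'_n-\sigma_ng'_n+\delta_nf'_n .
\end{aligned}
\end{equation}

\begin{proposition}\label{reduce}
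The $\mathcal R$-invariant fields $U$ with spectrum in $\Sigma$ have linear coordinates $(A_n,f_n,g_n,f_n',g_n')_{n\ge0}$ with the following properties. The number $A_n$ determines $\hat U$ on $[M^nk]$, and $f_n,g_n,f_n',g_n'$ determine it on $[M^np]\cup[M^nq]$, through isomorphisms that do not depend on $n$. One has $\|\Pi_1U\|^2=8A_0^2$. Every solution of \eqref{chain} with finitely many nonzero components gives a solution of \eqref{res}.
\end{proposition}
\begin{proof}
Write $U=\sum_{\xi\in\Sigma}a(\xi)h(\xi)e^{i\xi\cdot x}+\text{c.c.}$, where the waves have positive frequency and $h(M\xi)=h(\xi)$. An element $R$ with $r_1r_2=-1$ reverses frequencies. Invariance therefore means that $a(R\xi)$ is a fixed unimodular multiple of $a(\xi)$ if $r_1r_2=1$, and of $\overline{a(\xi)}$ if $r_1r_2=-1$.

The orbits of $p$ and $q$ are free, so $P_n=a(M^np)$ and $Q_n=a(M^nq)$ are arbitrary complex numbers. The vector $k$ is fixed by $\operatorname{diag}(1,-1,1)$, so $a(M^nk)$ is restricted to a real line. We choose the phase of $h(k)$ so that $A_n=a(M^nk)$ is real. The orbit $[k]$ has four elements, whence $\|\Pi_1U\|^2=8A_0^2$.

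By Lemma \ref{closure} and equivariance, $B_r$ preserves this class of fields. Each element of $[M^np]\cup[M^nq]$ lies in exactly one triad of each type \eqref{two}. In the second triad the amplitudes at $M^n\tilde q$ and $M^{n+1}\tilde k$ are unimodular multiples of $\bar Q_n$ and $A_{n+1}$. The vector $M^nk$ lies in two triads of the first type and, for $n\ge1$, in two of the second. The two triads of each type are mirror images under $\operatorname{diag}(1,-1,1)$, and give conjugate contributions. Thus \eqref{triad} yields
\begin{align*}
\dot P_n&=\vartheta_1M^n\big(\gamma_1A_n\bar Q_n+\gamma_2A_{n+1}Q_n\big)-\nu b^2M^{2n}P_n,\\
\dot Q_n&=\vartheta_2M^n\big(\gamma_1A_n\bar P_n+\bar\gamma_2A_{n+1}P_n\big)-\nu c^2M^{2n}Q_n,\\
\dot A_n&=-2M^n\operatorname{Re}(\bar\gamma_1P_nQ_n)-2M^{n-1}\operatorname{Re}(\bar\gamma_2P_{n-1}\bar Q_{n-1})-\nu M^{2n}A_n,
\end{align*}
with $|\gamma_1|=|\gamma_2|=\alpha$. Changing the phases of $P_n$ and $Q_n$ rotates $\gamma_1$ by the sum and $\gamma_2$ by the difference of the two angles. We may therefore assume $\gamma_1=\alpha$ and $\gamma_2=-\alpha$. System \eqref{chain} follows upon setting
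\[
f_n+ig_n'=\frac{P_n}{\sqrt{\vartheta_1}}+\frac{Q_n}{\sqrt{\vartheta_2}},\qquad
g_n+if_n'=\frac{P_n}{\sqrt{\vartheta_1}}-\frac{Q_n}{\sqrt{\vartheta_2}} .\qedhere
\]
\end{proof}

Let $E_n=A_n^2+\frac12(f_n^2+g_n^2+f_n'^2+g_n'^2)$. Since $\sigma_n-\delta_n\ge\nu M^{2n}$, solutions with finitely many nonzero components are global and satisfy
\begin{equation}\label{energy}
\sum_nE_n(t)+2\nu\int_0^t\sum_nM^{2n}E_n\le\sum_nE_n(0).
\end{equation}

\section{Long time behavior of the chain}
Let $\Lambda$ be a large parameter, and set
\begin{gather*}
\rho=0.99,\qquad \ell_n=\Lambda\rho^n,\qquad L_n=\kappa_n\ell_n=\kappa_0\Lambda(\rho M)^n,\\
d_n=14\ \ (n\text{ even}),\qquad d_n=10\ \ (n\text{ odd}),\qquad D=\sum_{n\ge0}d_n\rho^n,\\
T=(2D+36)\Lambda,\qquad I=[(2D+20)\Lambda,\,T].
\end{gather*}
Given any set $\cB$ of even nonnegative integers, we take the initial data
\begin{equation}\label{data}
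A_0=1,\quad A_n=0\ (n\ge1),\quad f_n=g_n=e^{-d_nL_n},\quad f_n'=0,\quad g_n'=e^{-14L_n}\mathbf 1_{\cB}(n).
\end{equation}
The \emph{truncation at $n_*$} is obtained by replacing $f_n,g_n,g'_n$ by zero for $n\ge n_*$. The corresponding solution of \eqref{chain} has finitely many nonzero components. The viscosity is tied to an even integer $N$ by
\begin{equation}\label{window}
\nu=e^{-vL_N},\qquad 7\le v\le7.2 .
\end{equation}

\begin{theorem}\label{chainthm}
There is $N_0$ such that for every $\eps>0$ and all sufficiently large $\Lambda$ the following holds. Let $\cB$ be arbitrary, let $N\ge N_0$ be even, let $\nu$ satisfy \eqref{window}, and let $n_*\ge N+2$. Then the truncated solution satisfies, for all $t\in I$:
\begin{itemize}
\item[(i)] if $N\notin\cB$, then $|A_0-1|+(E_0-A_0^2)+\sum_{n\ge1}E_n\le\eps$;
\item[(ii)] if $N\in\cB$, then $\sum_{n<N}E_n\le\eps$.
\end{itemize}
\end{theorem}

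We regard $A_n$ as the velocity of \emph{particle} $n$, and call $f_n,g_n,f_n',g_n'$ the variables of \emph{bond} $n$. Put
\[
X_n(t)=\int_0^tA_n,\qquad Y_n=X_n-X_{n+1},\qquad Y_n'=X_n+X_{n+1}.
\]

\subsection{A rationale behind the choice of the data}
This subsection is heuristic. If $\nu=0$, then $f_n=e^{\kappa_nY_n-d_nL_n}$ and $g_n=e^{-\kappa_nY_n-d_nL_n}$. So \eqref{chain} is a Toda chain of equal masses, with very steep walls at $Y_n=\pm d_n\ell_n$. At each wall two neighbors exchange their velocities. Particle $0$ hits particle $1$, which hits particle $2$, and so on, and the whole sequence takes time about $D\Lambda$.

The term $\delta_n$ feeds each variable into its partner. When one wall is approached, this draws the opposite wall to within $\ln(1/\nu)/\kappa_n$ of it. The first bond on which this matters is $N$. There particle $N+1$ is stopped by the new wall before it reaches particle $N+2$, and it pulls particle $N$ forward. The lengths $d_n\ell_n$ are chosen so that each particle then pulls its predecessor, down to particle $0$. If $N\in\cB$, viscosity also creates two walls for $Y_N'$. These confine particle $N$ and block the return.

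\subsection{Walls and collisions}
In the rest of this section, $o(\cdot)$ refers to $\Lambda\to\infty$. It is uniform in $t\le T$ and in $n,N,n_*,v,\cB$. We define $L_n$ for negative $n$ by the same formula, and set $\epsilon_n=e^{-L_{n-1}/3}$. Any factor $C^n\Lambda^C$ is $e^{o(L_{n-2})}$. In particular $\sigma_nT=o(1)$ for $n\le N$. By \eqref{energy}, every variable is bounded by $2$ in absolute value.

\begin{lemma}\label{walls}
Let $(f,g,Y)$ be $(f_n,g_n,Y_n)$ or $(f'_n,g'_n,Y'_n)$, and drop the index $n$. The functions $\tilde f=fe^{-\kappa Y+\sigma t}$ and $\tilde g=ge^{\kappa Y+\sigma t}$ are nonnegative and nondecreasing. Moreover:
\begin{itemize}
\item[(a)] $(f+g)(t)\le(f+g)(0)\exp\big(\kappa\int_0^t|\dot Y|\big)$.
\item[(b)] If $n<N$ and $|Y|\le100\ell$ on $[0,t]$, then $\tilde f(t)-f(0)$ and $\tilde g(t)-g(0)$ are at most $e^{-500L}$.
\item[(c)] If $n=N$ and $t\ge t_0$, then, with extrema taken over $[t_0,t]$,
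\[
\tilde f(t)\le\tilde f(t_0)+e^{-\kappa\min Y-vL+o(L)},\qquad \tilde g(t)\le\tilde g(t_0)+e^{\kappa\max Y-vL+o(L)} .
\]
\item[(d)] If $n=N$ and $t\ge t_0+1/\kappa$, then
\[
\tilde f(t)\ge\tilde g(t_0)\,e^{-2\kappa Y(t_0)-vL-o(L)},\qquad \tilde g(t)\ge\tilde f(t_0)\,e^{2\kappa Y(t_0)-vL-o(L)} .
\]
\end{itemize}
\end{lemma}
\begin{proof}
By \eqref{chain},
\[
\dot{\tilde f}=\delta e^{-2\kappa Y}\tilde g=\delta g\,e^{-\kappa Y+\sigma t},\qquad \dot{\tilde g}=\delta e^{2\kappa Y}\tilde f=\delta f\,e^{\kappa Y+\sigma t}.
\]
This gives positivity and monotonicity. Part (a) follows by adding the equations for $f$ and $g$, since $\sigma\ge\delta$. For (b) and (c), integrate the identities above and use $f,g\le2$. In (b) one has $\nu\le e^{-7\rho ML_n}\le e^{-693L_n}$. For (d), integrate over $[t_0,t_0+1/\kappa]$, where $\kappa Y$ changes by at most $4$, and use $\delta_N/\kappa_N=e^{-vL_N+o(L_N)}$.
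\end{proof}

We call a variable of bond $j$ \emph{small} if it is at most $e^{-L_j/4}$. Suppose that all variables of bonds $j-1$ and $j$ are small during some time interval. The force on particle $j$ then has integral at most $\epsilon_j$, and viscosity only reduces $|A_j|$. Hence
\begin{equation}\label{passive}
|A_j|\ \text{increases by at most $\epsilon_j$ on that interval.}
\end{equation}

\begin{lemma}\label{collision}
Let $n\le N$, and let $(z,A_+,A_-)$ be $(f_n,A_n,A_{n+1})$ or $(g_n,A_{n+1},A_n)$. Suppose that on $[t_0,t_1]$ all bond variables except $z$ are small. Suppose also that at $t_0$ the variable $z$ is small and $(A_+,A_-)=(1,0)+o(1)$. Then $[t_0,t_1]$ consists of three consecutive intervals, of which the last two may be empty, such that:
\begin{itemize}
\item on the first, $(A_+,A_-)=(1,0)+o(1)$;
\item the second has length $o(\ell_n)$, and $\ln z=o(L_n)$ at its beginning;
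\item on the third, $(A_+,A_-)=(0,1)+o(1)$.
\end{itemize}
If the third interval is not empty and $z(t_1)$ is small, then $A_\pm(t_1)=A_\mp(t_0)+O(\epsilon_n)$.
\end{lemma}
\begin{proof}
Let $w=A_+-A_-$ and $w_0=w(t_0)$. By \eqref{chain} and \eqref{window},
\[
|\dot w+\kappa_nz^2|+|\dot z-\kappa_nwz|+|\dot A_++\dot A_-|\le\epsilon_n/T .
\]
So $A_++A_-$ is constant up to $O(\epsilon_n)$, and $w^2+z^2=w_0^2+O(\epsilon_n)$.

Put $\theta=L_n^{-1/2}$, so that $\epsilon_n=o(\theta)$. In the band $|w|\le w_0-\theta$ we have $z^2\ge\theta/2$, and therefore $\dot w\le-\kappa_n\theta/4$. Thus $w$ crosses the band at most once, downwards, in a time $O(1/(\kappa_n\theta))=O(\theta\ell_n)$. This crossing is the second interval. Before it $w=w_0+o(1)$, and after it $w=-w_0+o(1)$. If $z(t_1)$ is small, then $w(t_1)^2=w_0^2+O(\epsilon_n)$, which gives the last assertion.
\end{proof}

\subsection{Proof of Theorem \ref{chainthm}}
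\emph{Step 1: the route.} Consider the ideal motion in which one particle at a time moves at unit speed, through the following flights:
\[
\begin{array}{lll}
X_n:& 0\to d_n\ell_n, & n=0,1,\dots,N,\\
X_{N+1}:& 0\to v\ell_N,&\\
X_n:& d_n\ell_n\to 2d_{n-1}\ell_{n-1},\qquad & n=N,N-1,\dots,1,\\
X_0:& 14\ell_0\to\cdots & \text{until time }T .
\end{array}
\]
In the last flight $X_0=t-2\sum_{n<N}d_n\ell_n-v\ell_N$. We choose $N_0$ so that this is within $\Lambda/2$ of $t-2D\Lambda$.

Consecutive flights are separated by a collision. To the collisions we associate, in order, the \emph{active} variables
\[
f_0,\ f_1,\ \dots,\ f_N,\ g_N,\ g_{N-1},\ \dots,\ g_0 .
\]
The \emph{stage} of a collision runs from the midpoint of the preceding flight to the midpoint of the following one. The first stage starts at time $0$, and the last one ends at $T$.

Along the route, $Y_n/\ell_n$ moves as follows:
\begin{equation}\label{route}
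0\nearrow d_n\searrow-d_n\nearrow y_n\quad(n<N),\qquad\quad 0\nearrow14\searrow14-v\nearrow y_N\quad(n=N).
\end{equation}
For $n<N$ the descent pauses at $d_n-\rho d_{n+1}\in\{4.1,-3.86\}$. The final values satisfy
\[
y_0\le8.5,\qquad y_n=\frac{2d_{n-1}}\rho-2d_n\in\{-7.79\ldots,\ 8.28\ldots\}\quad(0<n<N),\qquad y_N=\frac{20}\rho-v<13.21 .
\]
Every flight of particle $n$ or $n+1$ has length at least $6\ell_n$, for $n\le N$.

\smallskip
\emph{Step 2: the bootstrap assumption.} For the true solution, a stage ends when the particle that was hit reaches the midpoint of its ideal flight. If $N\in\cB$, we stop for now at the first time $t_b$ at which $X_N=13\ell_N$. Assume that up to some time $t^*$,
\begin{equation}\label{H}
\text{in each stage, all bond variables other than the active one are small.}
\end{equation}
We show by induction on the stages that, on $[0,t^*]$,
\begin{equation}\label{follow}
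\text{each $X_j$ follows the route up to $o(\ell_j)$, and }\int_0^t|A_j|=X_j+o(\ell_j).
\end{equation}
We also show that at the beginning of each stage the moving particle has velocity $1+O(\sum_n\epsilon_n)$, and every other particle $j$ has velocity $O(\epsilon_{j-1})$.

\smallskip
\emph{Step 3: the bond variables.} We first record what \eqref{follow}, known up to time $t$, implies at time $t$. For $n<N$, Lemma \ref{walls}(b) and $Y_n'\ge-o(\ell_n)$ give
\begin{equation}\label{low}
f_n=e^{\kappa_nY_n-d_nL_n+o(L_n)},\qquad g_n=e^{-\kappa_nY_n-d_nL_n+o(L_n)},\qquad f_n'+g_n'\le e^{-L_n}.
\end{equation}
For $n>N$, both $Y_n$ and $Y_n'$ have total variation at most $7.3\ell_n$. By Lemma \ref{walls}(a), all variables of these bonds are at most $e^{-2L_n}$. The primed variables of bond $N$ vanish if $N\notin\cB$. If $N\in\cB$, they are at most $e^{-L_N+o(L_N)}$ up to time $t_b$, again by (a).

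Now consider $f_N$ and $g_N$, and drop the index. Let $t_c$ be the end of the first interval of Lemma \ref{collision} in the stage of $f_N$. For $t\le t_c$ particle $N+1$ is at rest, so $\int_0^t|\dot Y|=Y(t)+o(\ell)$. The monotonicity of $\tilde f$, together with (a) and (c), gives
\begin{equation}\label{top1}
f=e^{\kappa Y-14L+o(L)},\qquad g\le e^{-vL+o(L)}\qquad(t\le t_c).
\end{equation}
Since $\ln f(t_c)=o(L)$, we have $Y(t_c)=14\ell+o(\ell)$. Since $f\le2$ and $\tilde f\ge e^{-14L}$, we have $Y\le14\ell+o(\ell)$ at all times. Apply (d) with $t_0=t_c-1/\kappa$, and (c) with $t_0=0$. They give $\tilde g=e^{(14-v)L+o(L)}$ for $t\ge t_c$. As $g\le2$, this forces $Y\ge(14-v)\ell-o(\ell)$ for $t\ge t_c$. Then (c) with $t_0=t_c$ gives $\tilde f=e^{-14L+o(L)}$. In summary,
\begin{equation}\label{top2}
f=e^{\kappa Y-14L+o(L)},\qquad g=e^{-\kappa Y+(14-v)L+o(L)}\qquad(t\ge t_c).
\end{equation}
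The second formula describes the wall created by viscosity.

\smallskip
\emph{Step 4: the induction.} Apply Lemma \ref{collision} in a stage on bond $n$, with active variable $z$. During the first interval the incoming particle continues its flight and its partner stays at rest. By \eqref{low}--\eqref{top2}, $\kappa_n^{-1}\ln z$ equals minus the distance from $Y_n$ to the corresponding turning point in \eqref{route}, up to $o(\ell_n)$. Since $z\le2$, the first interval cannot last beyond that point. Since $\ln z=o(L_n)$ at its end, it cannot end earlier.

The second interval moves both particles by $o(\ell_n)$. In the third, the partner performs its flight. At the end of the stage $Y_n$ is about $3\ell_n$ or more away from the turning point. So $z\le e^{-2L_n}$, and the two velocities have been exchanged up to $O(\epsilon_n)$. All other particles obey \eqref{passive}.

These errors do not accumulate. The velocity of the moving particle changes by $O(\epsilon_n)$ in each of the two stages on bond $n$. When particle $j$ stops on the way up, it inherits the residual velocity $O(\epsilon_{j+1})$ of particle $j+1$, with an error $O(\epsilon_j)$. When it stops on the way down, it inherits the residual velocity $O(\epsilon_{j-1})$ of particle $j-1$, with an error $O(\epsilon_{j-1})$.

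For the positions, note that $T\epsilon_{j-1}=o(\ell_j)$. Particle $j$ takes part in at most four stages, each of length $O(\ell_j)$. On the way up it stops at a prescribed distance from particle $j+1$, which is still at $o(\ell_j)$. On the way down it stops at a prescribed distance from the first resting place of particle $j-1$. This proves \eqref{follow}. The elapsed time equals the length of the route covered, up to $o(\Lambda)$.

\smallskip
\emph{Step 5: proof of (i).} Compare \eqref{route} with \eqref{low}--\eqref{top2}. Outside its own stage, each of $f_n,g_n$ with $n\le N$ is at most $e^{-\frac34L_n+o(L_n)}$. The closest approach is $y_N<13.21$ against the wall at $14$. Together with the other bounds of Step 3, this gives \eqref{H} with $e^{-L_n/2}$ in place of $e^{-L_n/4}$. The active variable satisfies the same improved bound at the end of every stage but the last. There are finitely many variables, so by continuity \eqref{H} holds up to $T$ if $N\notin\cB$, and up to $t_b$ if $N\in\cB$.

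Let $N\notin\cB$ and $t\in I$. Then particle $0$ is in its last flight, with $19\ell_0\le X_0\le37\ell_0$, and $X_1=28\ell_0+o(\ell_0)$. Hence $g_0$ is small too. By Lemma \ref{collision}, $A_0=1+o(1)$ and $A_j=O(\epsilon_{j-1})$ for $j\ge1$. This proves (i).

\smallskip
\emph{Step 6: proof of (ii).} Let $N\in\cB$, and drop the index $N$ on the bond variables. We know that $t_b\le(D+1)\Lambda$, and that $Y$ and $Y'$ both equal $13\ell+o(\ell)$ at $t_b$. By monotonicity, $\tilde f\ge e^{-14L}$ and $\tilde g'\ge e^{-14L}$. Lemma \ref{walls}(d) with $t_0=0$ gives
\[
\tilde f'\ge e^{-(14+v)L-o(L)}\qquad(t\ge1/\kappa).
\]
Using (d) again, with $t_0=t_b-1/\kappa$, we get
\[
\tilde g\ge e^{(12-v)L-o(L)},\qquad \tilde g'\ge e^{(12-2v)L-o(L)}\qquad(t\ge t_b).
\]
All four bond variables are at most $2$. Therefore, on $[t_b,T]$ and up to errors $o(1)$,
\[
12-v\le Y/\ell\le14,\qquad 12-2v\le Y'/\ell\le14+v .
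\]
Since $X_N=(Y+Y')/2$, it follows that
\begin{equation}\label{trap}
1.1\,\ell_N\le X_N\le17.7\,\ell_N\qquad\text{on }[t_b,T].
\end{equation}
This bound holds whatever the particles above $N$ do.

Suppose that the variables of all bonds $n<N$ are small on $[t_b,t^*]$. By \eqref{passive}, each particle $j<N$ has velocity $O(\epsilon_{j-1})$ and stays at $d_j\ell_j+o(\ell_j)$. By \eqref{trap}, $|Y_{N-1}|\le9\ell_{N-1}$. Also $|Y_n|\le5\ell_n$ for $n<N-1$, and $0\le Y_n'\le100\ell_n$ for $n<N$. So \eqref{low} remains valid, and it bounds all these variables by $e^{-L_n/2}$. By continuity they stay small up to $T$. Hence $\sum_{n<N}E_n=o(1)$ on $[t_b,T]\supset I$. \qed

\section{Effect of viscosity}
Let $u_0^{\cB}$ be the field with coordinates \eqref{data}. It does not depend on $\nu$ or $\Omega$. Since $L_n=\kappa_0\Lambda(M^n)^{1+\ln\rho/\ln M}$, it belongs to any prescribed class $G^s$, $s>1$, once $m$ is large. As $\Lambda\to\infty$, it converges in every Sobolev space to a multiple of the cellular flow
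\[
(k_3\sin k_1x_1\cos k_3x_3,\ 0,\ -k_1\cos k_1x_1\sin k_3x_3).
\]
The main result of the paper is the following.

\begin{theorem}\label{main}
Let $s>1$ and $0<\eps<\frac14$. Take $m$ large depending on $s$, any admissible box, and $\Lambda$ large depending on $m$ and $\eps$. Then $u_0^{\cB}\in G^s$ for every set $\cB$ of even nonnegative integers, and there is $N_1$, independent of $\cB$, with the following property. Let $N\ge N_1$ be even, and suppose that
\[
7L_N\le\ln(1/\nu)\le7.2L_N,\qquad |\Omega|\ge e^{1/\nu}.
\]
Then every Leray--Hopf solution $u$ of \eqref{NS} with datum $u_0=u_0^{\cB}$ satisfies, for all $t$ in the fixed interval $I$,
\begin{itemize}
\item[(i)] $\|u(t)-e^{-\Omega t\cL}u_0\|\le\eps\|u_0\|$ and $\|\Pi_1u(t)\|\ge(1-\eps)\|u_0\|$, if $N\notin\cB$;
\item[(ii)] $\|\Pi_{M^{N-1}}u(t)\|\le\eps\|u_0\|$, if $N\in\cB$.
\end{itemize}
\end{theorem}

Thus the outcome along the sequence $\nu_N=e^{-7L_N}$, $N\ge N_1$ even, can be any prescribed binary sequence. The two corollaries below use the same choice of parameters.

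\begin{corollary}[Non-uniqueness of the limit]\label{continuum}
Let $\cB$ be the set of multiples of $4$, and let $u_0=u_0^{\cB}$. For every $t\in I$ and every $\theta\in[\eps,1-\eps]$ there is a sequence $\nu^j\to0$ with the following property. For any $|\Omega^j|\ge e^{1/\nu^j}$ and any corresponding Leray--Hopf solutions $u^j$,
\[
\|\Pi_1u^j(t)\|^2\longrightarrow\theta\,\|u_0\|^2 .
\]
In particular, the filtered solutions $e^{\Omega t\cL}u(t)$ have uncountably many weak limit points as $\nu\to0$ with $|\Omega|\ge e^{1/\nu}$.
\end{corollary}

\begin{corollary}[Finite predictability]\label{butterfly}
Let $u_0=u_0^{\emptyset}$. For even $N\ge N_1$ there is a trigonometric polynomial $\varphi_N$, with spectrum in $|\xi|\ge M^N$ and $\|\varphi_N\|\le C\nu_N^2$, such that $\varphi_N\to0$ in $C^\infty$ and the following holds. If $\nu=\nu_N$ and $|\Omega|\ge e^{1/\nu}$, then any Leray--Hopf solutions $u$ and $u^*$ with data $u_0$ and $u_0+\varphi_N$ satisfy
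\[
\|\Pi_1u(t)\|-\|\Pi_1u^*(t)\|\ge(1-3\eps)\|u_0\|\qquad\text{for all }t\in I .
\]
\end{corollary}

\subsection{Approximation by the limit resonant system}
Here $m$ and $\Lambda$ are fixed, and constants may depend on them. They do not depend on $\nu,\Omega,n_*$ or $\cB$. Let $U$ be the solution of \eqref{res} given by the truncation of \eqref{data} at $n_*$.

\begin{proposition}\label{approx}
There is $\nu^+>0$ such that for each $\nu^-\in(0,\nu^+)$ the following holds for all sufficiently large $n_*$. If $\nu\in[\nu^-,\nu^+]$ and $|\Omega|\ge e^{1/\nu}$, then every Leray--Hopf solution with datum $u_0^{\cB}$ satisfies
\[
\sup_{0\le t\le T}\|u(t)-e^{-\Omega t\cL}U(t)\|\le\nu .
\]
\end{proposition}
\begin{proof}
Let $n_\nu$ be the least $n\ge0$ with $\nu M^n\ge4\kappa_0$. For $n\ge n_\nu$ we have $\sigma_n-\delta_n\ge\kappa_n|A_n\pm A_{n+1}|$. So $f_n+g_n$ and $f_n'+g_n'$ do not increase, and are at most $2e^{-10L_n}$. It follows that $|A_n|\le C\kappa_ne^{-20L_{n-1}}$ for $n>n_\nu$. For $n\le n_\nu$ we use \eqref{energy} and the Cauchy--Schwarz inequality. We obtain
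\begin{equation}\label{crude}
K:=1+\sup_{[0,T]}|U|_3\le C\nu^{-3},\qquad \int_0^T|U|_1\le C+C\Big(\frac{n_\nu+1}\nu\Big)^{1/2}\le C\nu^{-2/3}.
\end{equation}

Let $B_\tau(V,V')=e^{\tau\cL}B(e^{-\tau\cL}V,e^{-\tau\cL}V')$. In $B_\tau(U,U)$, each interaction carries the factor $e^{i\tau\Phi}$. Define a symmetric bilinear form $\mathcal Q_\tau$, on fields with spectrum in $\Sigma$, by replacing this factor by $e^{i\tau\Phi}/(i\Phi)$ when $\Phi\ne0$, and by $0$ when $\Phi=0$. Then
\[
\partial_\tau\mathcal Q_\tau(U,U)=B_\tau(U,U)-B_r(U,U).
\]
By Lemma \ref{closure}, $|\mathcal Q_\tau(V,V')|_j\le C|V|_{j+1}|V'|_{j+1}$ for $j\le2$.

Put $W=-\Omega^{-1}\mathcal Q_{\Omega t}(U,U)$ and $u^a=e^{-\Omega t\cL}(U+W)$. Then $u^a$ solves \eqref{NS} with a force $F$ given by
\[
e^{\Omega t\cL}F=-\frac2\Omega\mathcal Q_{\Omega t}(U,\partial_tU)+B_{\Omega t}(U,W)+B_{\Omega t}(W,U+W)-\nu\Delta W .
\]
We have $|W|_2\le CK^2/|\Omega|$ and $|\partial_tU|_1\le CK^2$. Hence $\|F\|\le CK^4/|\Omega|$. Lemma \ref{stab} and \eqref{crude} now give, for small $\nu$,
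\[
\|u(t)-e^{-\Omega t\cL}U(t)\|\le\big(\|u_0^{\cB}-U(0)\|+C\nu^{-12}e^{-1/\nu}\big)\exp(C\nu^{-2/3}).
\]
The second term contributes at most $\nu/2$ if $\nu^+$ is small. The first tends to zero as $n_*\to\infty$, uniformly in $\cB$ and in $\nu\in[\nu^-,\nu^+]$.
\end{proof}

\subsection{Proof of Theorem \ref{main} and of its corollaries}
Let $\bar U$ be the field with $A_0=1$ and all other coordinates zero, and let $\eps'>0$. By Theorem \ref{chainthm} and Proposition \ref{reduce}, we can fix $\Lambda$ so that $\|u_0^{\cB}-\bar U\|\le\eps'$ and, for $t\in I$,
\begin{equation}\label{alt}
\|U(t)-\bar U\|\le\eps'\quad\text{if }N\notin\cB,\qquad\qquad \|\Pi_{M^{N-1}}U(t)\|\le\eps'\quad\text{if }N\in\cB .
\end{equation}
This holds for all $n_*\ge N+2$. We then take $N_1$ so large that \eqref{window} implies $\nu\le\min(\nu^+,\eps')$, and apply Proposition \ref{approx} with $n_*$ large. The group $e^{t\cL}$ is unitary and commutes with the projections, $\Pi_1\bar U=\bar U$, and $\|\bar U\|^2=8$. Theorem \ref{main} follows if $\eps'$ is a small multiple of $\eps$.

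For Corollary \ref{continuum}, let $N\equiv2\pmod4$ be large. Choose one $n_*\ge N+4$ for which Proposition \ref{approx} applies on the whole interval $[\nu_{N+2},\nu_N]$. The quantity $\|\Pi_1U(t)\|^2/\|u_0\|^2$ is continuous in $\nu$, because $U$ solves a finite system of ordinary differential equations. By \eqref{alt}, it exceeds $1-\eps$ at $\nu_N$ and is below $\eps$ at $\nu_{N+2}$. It therefore equals $\theta$ at some intermediate viscosity. Letting $N\to\infty$ and using Proposition \ref{approx} gives the required sequence. Since $\Pi_1$ has finite rank, different values of $\theta$ give different weak limits.

For Corollary \ref{butterfly}, take $\varphi_N=u_0^{\{N\}}-u_0^{\emptyset}$. Its only nonzero coordinate is $g_N'=e^{-14L_N}=\nu_N^2$, which decays faster than any power of $M^N$. Apply Theorem \ref{main}(i) to $u$ and Theorem \ref{main}(ii) to $u^*$, and note that $\|u_0+\varphi_N\|\le2\|u_0\|$. \qed

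\subsection{Remarks and discussions}
\begin{remark}
The non-uniqueness is not an effect of the fast phases $e^{i\Omega\omega t}$. The quantity $\|\Pi_1u\|$ is invariant under $e^{t\cL}$, and the conclusions hold for every $|\Omega|\ge e^{1/\nu}$. In particular they hold if one lets $|\Omega|\to\infty$ first and $\nu\to0$ afterwards.
\end{remark}

\begin{remark}
The outcome is decided at wavenumbers of order $M^N$. This is a power of $\ln(1/\nu)$, far below the dissipative range. In case (i), the energy inequality shows that at most a fraction $2\eps$ of the energy is dissipated up to time $T$. In case (ii) we do not determine whether the missing energy is dissipated or remains at small scales.
\end{remark}

\begin{remark}
The mechanism needs three-wave resonances, which the hydrostatic limit system of \cite{GILT} does not have. It also needs $\sum_n\kappa_n^{-1}\ln(1/f_n(0))<\infty$, which excludes analytic data. We do not know whether the conclusions hold on the cubic torus, for analytic data, or at a fixed rate of rotation. The threshold $e^{1/\nu}$ comes from the rough bound \eqref{crude}, and we do not claim that it is optimal.
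\end{remark}

\appendix
\section{Classification of the resonances}
We prove Lemma \ref{closure}. Let $\varpi(\xi)=|\xi_3|/(k_3|\xi|)$. It equals $1,\vartheta_1,\vartheta_2$ on the multiples of $[k],[p],[q]$, respectively. For $\xi=\eta+\zeta\ne0$, the number $|\Phi|/k_3$ is at least the distance from $\varpi(\xi)$ to the two \emph{targets}
\[
\varpi(\eta)+\varpi(\zeta),\qquad |\varpi(\eta)-\varpi(\zeta)| .
\]
Let shell $0$ be $[k]$, and let shell $j\ge1$ be $M^{j-1}([Mk]\cup[p]\cup[q])$. The vectors of shell $j$ have length $M^j(1+O(M^{-1}))$. Up to signs and errors $O(M^{-1})$, both $p/M$ and $q/M$ equal $\frac12(k_1,\sqrt3,k_3)$. All $O(\cdot)$ terms below are uniform in $\mu\in[0.8,0.9]$. Frequencies are homogeneous of degree zero, so we may rescale each pair.

\smallskip
\emph{Case 1: $\eta$ and $\zeta$ lie in the same orbit.} If $\lambda_\eta=\lambda_\zeta$, the coefficient \eqref{coef} vanishes. Otherwise $\omega_\eta+\omega_\zeta=(\eta_3-\zeta_3)/\lambda_\eta$, while $\omega_\xi=(\eta_3+\zeta_3)/\lambda_\xi$. Since $\eta_3=\pm\zeta_3\ne0$, exactly one of these numbers vanishes. So $\Phi\neq0$.

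\smallskip
\emph{Case 2: $\eta\in[Mk]$ and $\zeta\in[p]\cup[q]$.} The targets tend to $\frac12$ and $\frac32$ as $m\to\infty$. Up to signs, $\xi/M$ is close to $(s_1k_1,\frac{\sqrt3}2,s_3k_3)$ with $s_1,s_3\in\{\frac12,\frac32\}$. For $(s_1,s_3)=(\frac32,\frac32)$, $(\frac32,\frac12)$ and $(\frac12,\frac32)$, the value of $\varpi(\xi)$ is close to
\[
\frac{\sqrt3}2,\qquad \frac1{2\sqrt{2+\mu}}<0.3,\qquad \frac3{2\sqrt{2-\mu}}\in(1.36,1.44),
\]
respectively, so $\Phi\ne0$. For $s_1=s_3=\frac12$, the vector $\xi$ lies exactly in the other orbit among $[p],[q]$. This is the second triad in \eqref{two}.

\smallskip
\emph{Case 3: $\eta\in[p]$ and $\zeta\in[q]$.} The targets are $1$ and $\vartheta_1-\vartheta_2$. We have $|\xi_1|\in\{k_1,Mk_1\}$, $|\xi_2|\in\{0,2y\}$ and $|\xi_3|\in\{k_3,Mk_3\}$.

Suppose $|\xi_3|=Mk_3$. Then either $\xi\in[Mk]$, which is the second triad, or $\varpi(\xi)$ is close to one of $1/k_3$, $\frac12$ and $(3+k_3^2)^{-1/2}$. None of these is near a target.

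Suppose $|\xi_3|=k_3$. Then either $\xi\in[k]$, which is the first triad, or $|\xi|\ge Mk_1$. In the latter case $M\varpi(\xi)\le1/k_1<1.06$. On the other hand, $M(\vartheta_1-\vartheta_2)>1.19$ by \eqref{asy}. So $\Phi\ne0$.

\smallskip
\emph{Case 4: $\eta$ lies $j\ge1$ shells above $\zeta$.} Then $\varpi(\xi)=\varpi(\eta)+O(M^{-j})$. Both targets are at distance at least $\frac13$ from $\varpi(\xi)$, unless $\varpi(\zeta)=1$ and $\varpi(\eta)\in\{\vartheta_1,\vartheta_2\}$. In that case resonance requires
\begin{equation}\label{need}
\varpi(\xi)-\varpi(\eta)=1-2\varpi(\eta)=\mp\frac{1+\mu/4}M+O(M^{-2}),
\end{equation}
with the upper sign if $\varpi(\eta)=\vartheta_1$. For $j\ge2$ this fails by at least $1/M$.

For $j=1$ we may take $\eta\in[p]\cup[q]$ and $\zeta\in[k]$. Let $s_i$ be the sign of $\eta_i\zeta_i$, for $i=1,3$. Taylor's formula gives
\[
M\big(\varpi(\xi)-\varpi(\eta)\big)=s_3-\tfrac14\big(s_1k_1^2+s_3k_3^2\big)+O(M^{-1}).
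\]
The main term is $\frac34s_3$ if $s_1=s_3$, and $(1+\mu/4)s_3$ if $s_1=-s_3$. So \eqref{need} forces $(s_1,s_3)=(1,-1)$ when $\eta\in[p]$, and $(s_1,s_3)=(-1,1)$ when $\eta\in[q]$. Then $\xi$ lies in $[q]$ or $[p]$, respectively. This is the first triad.

\smallskip
Within a triad \eqref{two} the frequencies are $\pm k_3$, $\pm\vartheta_1k_3$ and $\pm\vartheta_2k_3$. The only resonant choices of signs express $1=\vartheta_1+\vartheta_2$, and they give \eqref{triad} and its conjugate. Finally, up to scaling there are finitely many interactions between equal or adjacent shells. For all other interactions we have shown that $|\Phi|\ge k_3/M$. This gives the constant $c_0$. \qed

\end{document}
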